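\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Global classical solutions for a thin film with surfactant]{Global classical solutions to a thin film model with capillary effects and insoluble surfactant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lubrication model for a capillary film that carries an insoluble, diffusing surfactant and does not slip on its substrate. For large data, only weak solutions of this degenerate cross-diffusion system were known to exist globally. We prove that a positive film never ruptures: initial data of any size give rise to a unique global classical solution, which converges exponentially to the flat state. The result covers Sheludko's equation of state and every smooth non-increasing law that saturates at high concentration. For an arbitrary smooth non-increasing law, the solution can break down only if the concentration becomes unbounded.
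\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A surfactant spreading on a viscous film drags the liquid along and leaves a thinned region behind. Whether this thinning can open a dry spot in finite time is a basic question about such flows. In the lubrication regime, without gravity and van der Waals forces, the film height $h$ and the surfactant concentration $\Gamma$ solve \cite{JG92,GW06}
\begin{align}
\partial_t h+\partial_x\Big(\frac{h^3}{3}\,\partial_x^3h+\frac{h^2}{2}\,\partial_x\sigma(\Gamma)\Big)&=0, \label{a1}\\
\partial_t\Gamma+\partial_x\Big(\frac{h^2}{2}\,\Gamma\,\partial_x^3h+h\,\Gamma\,\partial_x\sigma(\Gamma)\Big)&=D\,\partial_x^2\Gamma \label{a2}
\end{align}
for $t>0$ and $x\in(0,1)$, together with
\begin{equation}\label{a3}
\partial_xh=\partial_x^3h=\partial_x\Gamma=0\ \text{ at } x\in\{0,1\},\qquad (h,\Gamma)(0)=(h_0,\Gamma_0).
\end{equation}
The diffusivity $D$ is a positive constant and the surface tension $\sigma$ is non-increasing. Standard choices are Sheludko's law
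\begin{equation}\label{a4}
\sigma(s)=(B+1)\Big[1-s+\Big(\frac{B+1}{B}\Big)^{1/3}s\Big]^{-3}-B,\qquad B\in(0,\infty),
\end{equation}
and the linear law $\sigma(s)=1-s$.

Global weak solutions were constructed by Garcke and Wieland \cite{GW06}; see also \cite{BGN03} for a truncated system and \cite{CT13} for a related model. Escher, Hillairet, Lauren\c{c}ot and Walker \cite{EHLW12} obtained weak solutions with $h,\Gamma\ge0$ when $-\sigma'$ is positive, bounded, and decays no faster than $s^{-\theta}$ for some $\theta<1$. This leaves out \eqref{a4}. Bruell \cite{Br20} proved local well-posedness for positive data and studied the stability of flat states. Bruell and Granero-Belinch\'on \cite{BG20} obtained global solutions with exponential decay under explicit size conditions. Because \eqref{a1} degenerates at $h=0$, both \cite{EHLW12} and \cite{BG20} express the expectation that classical solutions are in general only local in time. The scalar theory does not decide the matter. For $\partial_th+\partial_x(h^n\partial_x^3h)=0$, the classical entropy estimates preserve positivity if $n\ge7/2$ \cite{BF90,BBDK94,BBD95}, and rupture occurs if $0<n<1$ \cite{HJ26}, whereas \eqref{a1} has $n=3$.

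We show that, contrary to this expectation, classical solutions of \eqref{a1}--\eqref{a3} are global. Our assumptions are:
\begin{itemize}
\item[(H1)] $\sigma\in C^\infty([0,\infty))$ and $\sigma'\le0$.
\item[(H2)] There is $\sigma_0>0$ such that $(1+s)|\sigma'(s)|+(1+s)^2|\sigma''(s)|\le\sigma_0$ for $s\ge0$.
\end{itemize}
Condition (H2) only restricts $\sigma$ at infinity. It holds for \eqref{a4}, and for $\sigma(s)=-\log(1+s)$, which is the limiting case $\theta=1$ left open in \cite{EHLW12}. It also holds for every law satisfying (H1) that is constant above a critical micelle concentration. No smallness is required of the data, of $\sigma_0$, or of $1/D$.

The results are stated in {\bf Section~\ref{sec:mr}}. In {\bf Section~\ref{sec:co}} we prove a functional inequality for the capillary term. In {\bf Section~\ref{sec:nr}} we control the Marangoni term and exclude rupture. Global existence and convergence follow in {\bf Section~\ref{sec:ge}}.

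\section{Strong solutions and main results}\label{sec:mr}

Even reflection turns \eqref{a1}--\eqref{a3} into a problem on $\T=\mathbb R/2\mathbb Z$. We work on $\T$ and never use evenness, so the results also hold for periodic boundary conditions. We write $\|\cdot\|_p$ for the norm of $L_p$, $\sigma$ for $\sigma(\Gamma)$, and $\bar h,\bar\Gamma$ for the conserved mean values. Introduce the mean velocity, the surface velocity and the surface elasticity,
\[
v:=\frac{h^2}{3}h_{xxx}+\frac h2\sigma_x,\qquad u:=\frac32v+\frac h4\sigma_x,\qquad E:=-\Gamma\sigma'(\Gamma).
\]
The system then reads $h_t+(hv)_x=0$ and $\Gamma_t+(\Gamma u)_x=D\Gamma_{xx}$.

We begin with the energy estimates under (H1)--(H2). Consider a solution with $h>0$ and $\Gamma\ge0$ which is smooth for $t>0$ and continuous in $H^2\times H^1$ up to $t=0$. Constants $c,C>0$ may depend on $\sigma$, $D$ and the initial data, but not on time. By the strong maximum principle $\Gamma>0$ for $t>0$, unless $\Gamma\equiv0$; in that case all terms containing $\Gamma$ are to be omitted. Define $g$ and $\chi$ by
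\[
g''(s)=-\sigma'(s)/s,\qquad \chi''(s)=(1+s)^{-2},\qquad g=g'=\chi=\chi'=0\ \text{ at } s=\bar\Gamma .
\]
Both lie between $0$ and $C(s-\bar\Gamma)^2$. As in \cite{GW06,EHLW12},
\[
\frac{d}{dt}\int\Big(\frac{h_x^2}{2}+g(\Gamma)\Big)=-\int\Big(\frac{3v^2}{h}+\frac h4\sigma_x^2+Dg''(\Gamma)\Gamma_x^2\Big).
\]
Thus $h$ is bounded in $H^1$, and hence in $L_\infty$. Following a hint in the closing remark of \cite{EHLW12}, we also compute
\[
\frac{d}{dt}\int\chi(\Gamma)=\int\frac{\Gamma_x(\Gamma u-D\Gamma_x)}{(1+\Gamma)^2}\le-\frac D2\int\frac{\Gamma_x^2}{(1+\Gamma)^2}+\frac{\|u\|_2^2}{2D}.
\]
For a small $\varepsilon_0>0$, the quantities
\[
\cE:=\int\Big(\frac{h_x^2}{2}+g(\Gamma)+\varepsilon_0\chi(\Gamma)\Big),\qquad
\cD:=\int\Big(h^3h_{xxx}^2+\frac{u^2+v^2}{h}+\frac{\Gamma_x^2}{(1+\Gamma)^2}\Big)
\]
therefore satisfy
\begin{equation}\label{b1}
\cE'+c\,\cD\le0,\qquad \sup_t\|h\|_{H^1}+\int\cD\,dt\le C.
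\end{equation}
Next, \eqref{a2} gives
\begin{equation}\label{b2}
\sigma_t=(D\sigma_x+Eu)_x+f,\qquad f:=-u(\sigma_x+E_x)-D\sigma''(\Gamma)\Gamma_x^2 .
\end{equation}
By (H2), $E$ is bounded and $\sigma$ grows at most logarithmically. Conservation of mass and interpolation yield
\begin{equation}\label{b3}
\begin{gathered}
\|E\|_\infty+\|\sigma\|_4\le C,\qquad \|\sigma\|_\infty\le C(1+\cD)^{1/4},\\
\|\sigma_x\|_2^2+\|u\|_2^2+\|v\|_2^2+\|f\|_1\le C\cD.
\end{gathered}
\end{equation}

\begin{definition}
A pair $(h_0,\Gamma_0)\in H^2(0,1)\times H^1(0,1)$ is \emph{admissible} if $h_0>0$ and $\Gamma_0\ge0$ on $[0,1]$ and $\partial_xh_0(0)=\partial_xh_0(1)=0$. A \emph{strong solution} on $[0,T)$ is a pair
\[
(h,\Gamma)\in L_{2,loc}([0,T);H^4\times H^2)\cap H^1_{loc}([0,T);L_2\times L_2)
\]
with $h>0$ and $\Gamma\ge0$ on $[0,T)\times[0,1]$ which satisfies \eqref{a1}--\eqref{a3}.
\end{definition}

Our main result is the following.

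\begin{theorem}\label{T1}
Assume \emph{(H1)--(H2)}. For every admissible $(h_0,\Gamma_0)$, problem \eqref{a1}--\eqref{a3} has a unique strong solution on $[0,\infty)$. It is of class $C^\infty$ on $(0,\infty)\times[0,1]$, and there are $c,C,\omega>0$ such that, for all $t\ge0$,
\[
\min_{[0,1]} h(t)\ge c,\qquad \|h(t)-\bar h\|_{H^1}+\|\Gamma(t)-\bar\Gamma\|_\infty\le Ce^{-\omega t}.
\]
\end{theorem}

\begin{corollary}\label{C1}
Assume only \emph{(H1)}. If $\Gamma$ stays bounded along a maximal strong solution, then this solution is global and has the properties stated in Theorem~\ref{T1}.
\end{corollary}

The heart of the matter is an a priori estimate.

\begin{theorem}\label{T2}
Assume \emph{(H1)--(H2)} and let $T<\infty$. If a strong solution on $[0,T)$ is smooth for $t>0$, then $\inf_{[0,T)\times[0,1]}h>0$.
\end{theorem}

Its proof starts from a weighted form of the entropy $\int1/h$ of Bernis and Friedman \cite{BF90}. (Entropies with power weights were used by Fischer \cite{Fi14} to study the motion of the support.) For $\psi\in W^2_\infty(\T)$, integration by parts gives
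\begin{equation}\label{b4}
\frac{d}{dt}\int\frac\psi h=-\frac13Q_\psi(h)+\int\Big(\psi\frac{h_x}{h}-\frac{\psi_x}{2}\Big)\sigma_x,
\end{equation}
where
\[
Q_\psi(h):=\int\Big[2\psi h_{xx}^2-\psi_{xx}\Big(hh_{xx}+\frac{h_x^2}{2}\Big)\Big].
\]
We maximize $\int\psi/h$ over the translates and dilates of one weight. The result is a Morrey norm of $1/h$, strong enough to bound $h$ from below.

Two obstacles arise. First, $Q_\psi$ has no sign. We show that it is coercive when $\psi$ is a maximizing weight. Second, the bound on $\sigma_x$ in \eqref{b3} is too weak to absorb the Marangoni term where the film is thin and has small slope. There we use \eqref{b2} to write this term as a time derivative plus manageable errors, and we correct the entropy accordingly.

\section{Coercivity at critical weights}\label{sec:co}

There is no time variable in this section, and its auxiliary notation is local. Put $\jp x:=1+|x|$ and $y:=(3|x|+1)/4$. Define the even weight $\varphi\in W^2_\infty(\mathbb R)$ and $W:=-4x\varphi'-2\varphi$ by
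\[
\varphi=\begin{cases}\frac{11}6-\frac{x^2}2,&|x|\le1,\\[2pt] \frac4{3y},&|x|\ge1,\end{cases}
\qquad
W=\begin{cases}5x^2-\frac{11}3,&|x|\le1,\\[2pt] \frac{4(2y-1)}{3y^2},&|x|\ge1.\end{cases}
\]
Note that $W\ge-2\varphi$ everywhere, while $W\ge\varphi$ and $|\varphi'|=y^{-2}$ for $|x|\ge1$. With all integrals taken over $(-\Lambda,\Lambda)$, we set
\[
N(H):=\int\big(H''^2+\jp x^{-2}H'^2+\jp x^{-4}H^2\big)\jp x^{-3/2},\qquad \Theta:=\int\frac\varphi H .
\]

\begin{proposition}\label{P1}
There is $\eta\in(0,1)$ with the following property. If $\Lambda\ge1/\eta$, and if $H\in H^2(-\Lambda,\Lambda)$ is positive on $[-\Lambda,\Lambda]$ and satisfies
\begin{equation}\label{c1}
\int\frac WH\le\eta\Theta,\qquad \Big|\int\frac{\varphi'}H\Big|\le\eta\Theta,
\end{equation}
then $Q_\varphi(H)\ge\eta N(H)$.
\end{proposition}

Let $H_e$ and $H_o$ be the even and odd parts of $H$, so that $|H_o|<H_e$. By homogeneity we may assume
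\begin{equation}\label{c2}
\min_{[0,1]}H_e=1.
\end{equation}
We have $Q_\varphi(H)=2Q_+(H_e)+2Q_+(H_o)$, where $Q_+$ is the same integral over $(0,\Lambda)$.

\subsection{Reduction to the unit interval}

Let $U$ be $H_e$ or $H_o$, and put $A:=U(1)$ and $B:=U'(1)$. For $x\ge1$ write $U=y^2\kappa(\tau)$ with $\tau=\log y$, and set
\[
\mu:=\sqrt{11/2},\qquad \gamma:=\ddot\kappa+\mu\dot\kappa,\qquad F:=\|\gamma\|_{L_2(d\tau)}.
\]
Since $U_y=y(2\kappa+\dot\kappa)$ and $U_{yy}=2\kappa+3\dot\kappa+\ddot\kappa$, the contribution of $(1,\Lambda)$ to $Q_+(U)$ is
\[
\frac9{16}\int\Big[2\gamma^2+\frac d{d\tau}\big((6-2\mu)\dot\kappa^2+6\kappa\dot\kappa+7\kappa^2\big)\Big]d\tau .
\]
The quadratic form under the derivative is positive definite, so we may drop its value at the upper limit. At $\tau=0$ we have $\kappa=A$ and $\dot\kappa=\frac43B-2A$. On $(0,1)$ we integrate $UU''$ by parts, using $U(0)U'(0)=0$. As $\frac{19}4-2\mu<0.06$, we obtain $Q_+(U)\ge\cQ(U)$, where
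\[
\cQ(U):=\int_0^1\Big[\Big(\frac{11}3-x^2\Big)U''^2-\frac{U'^2}2\Big]+\frac{AB}4-\frac54B^2-0.06\Big(\frac32A-B\Big)^2+\frac98F^2 .
\]
We extend $\kappa$ to all $\tau\ge0$ by extending $\gamma$ by zero. With $\lambda(\tau):=1-e^{-\mu\tau}$, variation of constants gives
\begin{equation}\label{c3}
\Big|\kappa(\tau)-A-\frac{\lambda(\tau)}\mu\Big(\frac43B-2A\Big)\Big|\le\frac F\mu\|\lambda\|_{L_2(0,\tau)} .
\end{equation}
The ratio $\|\lambda\|_{L_2(0,\tau)}/\lambda(\tau)$ is at most $\sqrt\tau$. It increases with $\tau$ because $\lambda$ is log-concave. From $\|\lambda\|^2_{L_2(0,\tau)}=\tau-\lambda/\mu-\lambda^2/(2\mu)$ we see that it is less than $1.1$ for $\tau\le\log6$.

Finally, $|\dot\kappa|\le C(|A|+|B|+F)$. Summing over $U\in\{H_e,H_o\}$, we get
\begin{equation}\label{c4}
N(H)\le C\sum_U\big(A^2+B^2+\|U''\|^2_{L_2(0,1)}+F^2\big).
\end{equation}

\subsection{The even part}

From now on $A,B,F,\kappa$ refer to $H_e$. On $[0,1]$ write $H_e=A+a(x^2-1)+r$ with $a:=B/2$, and let $p:=\|r''\|_{L_2(0,1)}$. Since $r(1)=r'(0)=r'(1)=0$, the function $r''$ has mean zero and $r(x)=\int_x^1(s-x)r''(s)\,ds$. Hence
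\[
\operatorname{osc}r\le\frac p{\sqrt{12}},\qquad \Big|\int_0^1r\Big|\le\frac p{\sqrt{45}},\qquad\|r'\|_{L_2(0,1)}\le\frac p\pi .
\]
By \eqref{c2}, $1\le A\le1+a_++0.29p$ and $\max_{[0,1]}H_e\le1+|a|+0.29p$. The terms of $\cQ(H_e)$ which couple $a$ and $r$ add up to $-6a\int_0^1r$. Therefore
\[
\cQ(H_e)\ge7.42a^2+0.86aA-0.135A^2-0.9|a|p+2.6p^2+\tfrac98F^2 .
\]
Insert the bounds on $A$, separately for $a\ge0$ and for $a<0$. Young's inequality then gives
\begin{equation}\label{c5}
\cQ(H_e)\ge q:=7a^2+\min\{0.59a,\,0.86a\}+1.5p^2+\tfrac98F^2-0.142 .
\end{equation}
Let $\varrho:=\sqrt{q+0.17}$. Then $7(a+a_0)^2+1.5p^2+\frac98F^2\le\varrho^2$ for some $a_0\in(0,0.062)$, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{c6}
A\le1+0.45\varrho,\qquad \max_{[0,1]}H_e\le\bar A:=1.07+0.45\varrho .
\end{equation}
For $1\le y\le2$, \eqref{c3} gives $\kappa\le(1-\lambda)A+\lambda(0.15A+1.14a_++0.36F)$, and $1.14a_++0.36F\le0.55\varrho$. Thus
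\begin{equation}\label{c7}
H_e\le\bar Ay^2\quad\text{for }1\le y\le2,\quad\text{provided that }\varrho\le4.
\end{equation}

We also need the average
\[
L:=\int_0^1w(2-w)(4-3w)^2\,\kappa(-\log w)\,dw .
\]
Two integrations by parts show that $L=\frac{101}{30}A+(\frac83a-2A)k(0)+\int_0^\infty\gamma k\,d\tau$, where
\[
k(\tau):=\frac{16e^{-2\tau}}{\mu+2}-\frac{64e^{-3\tau}}{3(\mu+3)}+\frac{21e^{-4\tau}}{2(\mu+4)}-\frac{9e^{-5\tau}}{5(\mu+5)} .
\]
Here $k(0)=1.1008\ldots$ and $\|k\|_2^2=0.5550\ldots$ Completing squares in $a$, $p$ and $F$, we find
\begin{equation}\label{c8}
L\le1.17+4.11a_++0.34p+0.75F\le\tfrac94\big(q+\tfrac34\big).
\end{equation}

\subsection{The odd part}

We mark the quantities attached to $H_o$ by a subscript $o$, and put
\[
\begin{gathered}
b:=\frac{A_o+3B_o}4,\qquad \nu:=B_o-A_o=\int_0^1xH_o'',\\
p_o:=\|H_o''\|_{L_2(0,1)},\qquad n:=\big(2.4p_o^2+\tfrac98F_o^2\big)^{1/2} .
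\end{gathered}
\]
We have $\nu^2\le p_o^2/3$ and $\int_0^1H_o'^2\le A_o^2+p_o^2/\pi^2$. Moreover,
\[
-\tfrac12A_o^2+\tfrac14A_oB_o-\tfrac54B_o^2=-\tfrac32b^2-\tfrac{13}{32}\nu^2,\qquad \tfrac32A_o-B_o=\tfrac12b-\tfrac{11}8\nu .
\]
Using also $b^2\le1.3A_o^2+\frac{13}{16}p_o^2$, we obtain
\begin{equation}\label{c9}
\cQ(H_o)\ge n^2-1.53b^2\ge1.15p_o^2+\tfrac98F_o^2-2A_o^2 .
\end{equation}
For $0<x\le1$,
\[
\frac{H_o(x)}x=A_o-\int_0^1\Big(\min\Big\{\frac sx,1\Big\}-s\Big)H_o''\,ds=b-\int_0^1\Big(\min\Big\{\frac sx,1\Big\}-\frac s4\Big)H_o''\,ds .
\]
The first formula shows that
\begin{equation}\label{c10}
s_o:=\sup_{0<x\le1}|H_o(x)|/x\le|A_o|+p_o/\sqrt3,
\end{equation}
and the second that $|H_o/x-b|\le\sqrt{37/48}\,p_o\le0.57n$. For $1\le y\le6$, \eqref{c3} gives
\[
\Big|\kappa_o-b\Big(1-\frac{2\lambda}{3\mu}\Big)\Big|\le(1-\lambda)\tfrac34|\nu|+\lambda\big(0.032|\nu|+0.47F_o\big)\le0.62\,n\Big(1-\frac{2\lambda}{3\mu}\Big).
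\]
Define $m:=x$ on $(0,1]$ and $m:=y^2(1-\frac{2\lambda}{3\mu})$ for $x\ge1$. Since $y=6$ corresponds to $x=23/3$, we have proved
\begin{equation}\label{c11}
|H_o/m-b|\le0.62\,n\quad\text{on }(0,23/3].
\end{equation}

\subsection{Proof of Proposition~\ref{P1}}

Suppose that \eqref{c1} holds but $Q_\varphi(H)<\eta N(H)$. We derive a contradiction for small $\eta$. Below, $o(1)$ denotes quantities that tend to zero with $\eta$, uniformly in $H$ and $\Lambda$.

\smallskip\noindent\emph{Step 1: rough bounds.} Since $|A_o|\le A$, it follows from \eqref{c4}--\eqref{c6} and \eqref{c9} that
\[
0.595\varrho^2-1.8\varrho-2.17+1.15p_o^2+\tfrac98F_o^2\le q+\cQ(H_o)\le C\eta(1+\varrho^2+n^2).
\]
Hence $\varrho$ and $n$ are bounded. For small $\eta$ we deduce, using \eqref{c10} for the last bound,
\begin{equation}\label{c12}
q+\cQ(H_o)\le o(1),\qquad\varrho\le4,\qquad p_o\le1.8,\qquad s_o\le3.9 .
\end{equation}

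\smallskip\noindent\emph{Step 2: the positive part of $W$.} The negative part $W_-$ is supported in $x^2\le11/15$, and
\[
\int_0^1W_-<2.1,\quad \int_0^1xW_-=\frac{121}{180},\quad\int_0^1x^2W_-<0.31,\quad\int_0^1W_+>0.093 .
\]
Put $j:=1$ for $y<6$. For $y\ge6$ put $\vartheta:=11/(2y-1)\le1$ and
\[
j:=\tfrac12\big(\sqrt{1+\vartheta}+\sqrt{1-\vartheta}\big)\ge1-0.3\vartheta^2 .
\]
In the variable $w=1/y$,
\[
\int_0^1w(2-w)(4-3w)\,j\,dw\ge\frac{17}{12}-0.3\int_0^{1/6}242w^3dw>1.402 .
\]
The range $x>\Lambda$ contributes $o(1)$ to this integral and to $L$. The Cauchy--Schwarz inequality and \eqref{c8} therefore give, for small $\eta$,
\[
\int_1^\Lambda\frac{j^2W}{H_e}\,dx=\frac{16}9\int_{1/y(\Lambda)}^1\frac{j^2w(2-w)}\kappa\,dw\ge\frac{1.55}{q+3/4}.
\]
Also $\int_0^1W_+/H_e\ge0.093/\bar A$ and $\bar A\le2\varrho^2+1.16=2(q+3/4)$. Altogether,
\begin{equation}\label{c13}
\int_0^\Lambda\frac{j^2W_+}{H_e}\ge\frac{1.59}{q+3/4}.
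\end{equation}

Now introduce $\rho_e:=H_e/(H_e^2-H_o^2)\ge1/H_e$ and $\rho_o:=H_o/(H_e^2-H_o^2)$. Then \eqref{c1} becomes
\begin{equation}\label{c14}
\int_0^\Lambda W\rho_e\le\frac{\eta\Theta}2,\qquad\Big|\int_0^\Lambda|\varphi'|\rho_o\Big|\le\frac{\eta\Theta}2 .
\end{equation}
Since $W\ge\varphi$ for $x\ge1$, the first inequality implies $\Theta\le C\int_0^1\rho_e$.

\smallskip\noindent\emph{Step 3: the case where $H_o$ has a zero in $(0,23/3]$.} By \eqref{c11}, $|b|\le0.62n$ and $s_o\le1.24n$. So \eqref{c9} gives $\cQ(H_o)\ge0.41n^2$, and \eqref{c12} yields
\[
q\le o(1),\qquad s_o^2\le-3.8q+o(1)<0.65 .
\]
On $[0,1]$ we have $\rho_e\le(1-s_o^2x^2)^{-1}$, so $\Theta\le C$. On the support of $W_-$ this bound gives $\rho_e\le1+1.92s_o^2x^2$. By \eqref{c13} and \eqref{c14},
\[
\frac{1.59}{q+3/4}\le\int_0^1W_-\rho_e+o(1)\le2.1-2.3q+o(1).
\]
This is impossible, since $(2.1-2.3q)(q+\frac34)=1.575+0.375q-2.3q^2\le1.575+o(1)$.

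\smallskip\noindent\emph{Step 4: the case where $H_o$ has no zero in $(0,23/3]$.} After a reflection we may assume $H_o>0$ on this interval. Let $\theta\ge0$ be the infimum of $H_o/m$ there. By \eqref{c9} and \eqref{c11},
\begin{equation}\label{c15}
\cQ(H_o)\ge n^2-1.53(\theta+0.62n)^2\ge-3.72\,\theta^2 .
\end{equation}
Consider $I:=W\rho_e+\frac{44}3|\varphi'|\rho_o$. By \eqref{c14}, $\int_0^\Lambda I\le C\eta\Theta$. We bound $I$ from below in three regions.

For $y\ge6$, the Cauchy--Schwarz inequality gives
\[
I=\frac W2\Big(\frac{1+\vartheta}{H(-x)}+\frac{1-\vartheta}{H(x)}\Big)\ge\frac{j^2W}{H_e}.
\]
For $1\le y\le6$ we have $I\ge W/H_e+\frac{44}3\theta m/(y^2H_e^2)$. On $(0,1)$,
\[
I=\frac W{H_e}+\Big(\frac{44}3x+W\frac{H_o}{H_e}\Big)\rho_o,
\]
and the bracket is at least $\max\{x/3,\frac{44}3x-W_-\}$, because $H_o/H_e\le\min\{3.9x,1\}$.

These bounds first give $\int_0^1x\rho_o\le C(1+\eta\Theta)$. Since $\rho_e\le1+4x\rho_o$ on $(0,1)$, it follows again that $\Theta\le C$. Next, $\rho_o\ge\theta x/\bar A^2$ on $(0,1)$. For $1\le y\le2$ we have \eqref{c7} and $m\ge0.77y^2$. As
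\[
\int_0^1\Big(\frac{44}3x-W_-\Big)x\,dx+\frac{44}3\cdot\frac43\cdot0.77\int_1^2\frac{dy}{y^4}>8.6,
\]
we conclude from \eqref{c13} that
\[
\frac{8.6\,\theta}{\bar A^2}+\frac{1.59}{q+3/4}\le2.1+o(1).
\]
For small $\eta$ this forces $q\ge0.005$ and $8.6\,\theta\le2.1\,\bar A^2q/(q+\frac34)$. For $0\le\varrho\le4$ one has
\[
\bar A^2\sqrt q\le\varrho(1.07+0.45\varrho)^2\le2(\varrho^2+0.58)=2\big(q+\tfrac34\big).
\]
Hence $3.72\,\theta^2\le0.9q$. By \eqref{c12} and \eqref{c15}, $0.1q\le o(1)$, which contradicts $q\ge0.005$. \qed

\section{Absence of rupture}\label{sec:nr}

Throughout this section, $(h,\Gamma)$ is as in Theorem~\ref{T2}.

\subsection{A Morrey norm of $1/h$}

Fix an even function $|\cdot|_*$ on $\T$, smooth away from $0$, which equals $|x|$ for $|x|\le1/2$ and takes values in $[1/2,1]$ elsewhere. The exponent $\beta\in(1/2,3/5]$ will be fixed in Lemma~\ref{L2}. For $z=(x_0,R)\in\T\times(0,1/4]$ we define
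\[
\psi_z(x):=R^{-\beta}\varphi\Big(\frac{|x-x_0|_*}R\Big),\qquad\Phi(z,t):=\int\frac{\psi_z}{h(t)},\qquad M(t):=\sup_z\Phi(z,t).
\]
The function $M$ is continuous on $[0,T)$. We drop the index $z$ and let $\ell:=R+\operatorname{dist}(x,x_0)$. Then $\psi$ is comparable to $R^{1-\beta}/\ell$, and $\ell|\psi_x|+\ell^2|\psi_{xx}|\le C\psi$.

Every interval $J$ satisfies $\int_J1/h\le CM|J|^\beta$. By \eqref{b1}, $h\le2\min h$ on an interval of length $c(\min h)^2$. Consequently
\begin{equation}\label{d1}
(\min h)^{2\beta-1}\ge c/M,
\end{equation}
and it suffices to bound $M$.

Let $K\ge2$, and consider a time $t>0$ at which $K\le M(t)\le2K$. Given $z$, we rescale by
\[
S:=\frac{R^{-\beta}}K,\qquad G:=\frac{KS^3}R,\qquad H(\xi):=\frac{h(t,x_0+R\xi)}{SR},\qquad\tilde\varphi(\xi):=R^\beta\psi(x_0+R\xi).
\]
One may think of $S$ as the slope of the film at scale $R$. With integrals in $\xi$ taken over the period $|\xi|\le1/R$,
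\begin{equation}\label{d2}
\Phi=K\int\frac{\tilde\varphi}H,\qquad Q_\psi(h)=G\,Q_{\tilde\varphi}(H),\qquad\int_J\frac{d\xi}H\le C|J|^\beta .
\end{equation}
Let $N$ be the integral $N(H)$ over this period. The last inequality implies $N\ge c$. Finally we put
\[
\alpha:=\psi\frac{h_x}h-\frac{\psi_x}2,\qquad X:=\big\|\psi h_x/\sqrt h\big\|_2+\big\|\psi\sqrt h/\ell\big\|_2 .
\]

\begin{lemma}\label{L1}
We have
\[
\|\alpha\|_1\le CKSN^{1/4},\qquad\|\alpha\|_2\le CKSR^{-1/2}N^{1/2},\qquad X\le CKS^{3/2}N^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $I:=\int\jp\xi^{-3/2}H'^4/H^2$. The integration by parts familiar from entropy estimates \cite{BBD95} gives
\[
I=\int\frac{(\jp\xi^{-3/2}H'^3)'}{H}\le CI^{1/2}N^{1/2},
\]
so $I\le CN$. By H\"older's inequality,
\begin{align*}
\|\tilde\varphi H'/H\|_1&\le CI^{1/4}\Big(\int\jp\xi^{-5/6}H^{-2/3}\Big)^{3/4},\\
\|\tilde\varphi H'/H\|_2^2&\le CI^{1/2}\Big(\int\jp\xi^{-5/2}H^{-2}\Big)^{1/2},\\
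\|\tilde\varphi H'/\sqrt H\|_2^2+\int\jp\xi^{-4}H&\le CN^{1/2}.
\end{align*}
By \eqref{d2}, $\int_JH^{-2/3}\le C|J|^{11/15}$ whenever $|J|\ge1$. Summing over dyadic intervals bounds the integral in the first line.

For the second line, Sobolev's inequality on dyadic intervals shows that $|H'|\le P:=CN^{1/2}\jp\xi^{5/4}$ on $[\xi-1,\xi+1]$. We may assume $P\ge1$. If $H(\xi)\le1$, then $H\le2H(\xi)$ on an interval of length $H(\xi)/P$, and \eqref{d2} yields $1/P\le C(H(\xi)/P)^{1/2}$. So $1/H(\xi)\le CP$ in all cases, and
\[
\int\jp\xi^{-5/2}H^{-2}\le CN^{1/2}\int\frac{\tilde\varphi}H\le CN^{1/2}.
\]
The lemma follows by undoing the scaling and using $N\ge c$.
\end{proof}

\begin{lemma}\label{L2}
There are universal constants $\beta\in(1/2,3/5]$ and $\delta\in(0,1/2)$ such that $\Phi(z,t)\ge M(t)-\delta K$ implies $Q_\psi(h)\ge cGN-C$.
\end{lemma}

\begin{proof}
Let $R_0\le\min\{1/12,\eta/2\}$ be a small constant. Where $\ell\ge R_0$, the integrand of $Q_\psi(h)$ is at least $\psi h_{xx}^2-C(h^2+h_x^2)$. In view of \eqref{b1}, this proves the lemma if $R\ge R_0$. If $R<R_0$, it takes care of the region $|\xi|\ge\Lambda:=1/(2R)$. On $(-\Lambda,\Lambda)$ we have $\tilde\varphi=\varphi$, so by Proposition~\ref{P1} it remains to check \eqref{c1}.

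Consider $(\xi_0,s)\mapsto\Phi((x_0+R\xi_0,Re^s),t)$ on $[-1,1]^2$. Its gradient is Lipschitz continuous with constant $CK$, and it exceeds its value at the origin by at most $\delta K$. Hence its gradient at the origin is at most $C\sqrt\delta K$. In other words,
\[
\Big|\int\frac{\tilde\varphi'}H\Big|+\Big|\int\frac{\tilde W-(4\beta-2)\tilde\varphi}H\Big|\le C\sqrt\delta,\qquad\tilde W(\xi):=W(|R\xi|_*/R),
\]
with a universal $C$. We know that $1/2\le\int\tilde\varphi/H\le2$. For $|\xi|\ge\Lambda$ we have $\tilde W\ge\tilde\varphi$ and $|\tilde\varphi'|\le CR\tilde\varphi$. With $\eta':=C(\sqrt\delta+\beta-\frac12+R_0)$, it follows that
\[
\int_{|\xi|<\Lambda}\frac WH+\int_{|\xi|>\Lambda}\frac{\tilde\varphi}H\le\eta',\qquad\Big|\int_{|\xi|<\Lambda}\frac{\varphi'}H\Big|\le\eta' .
\]
Since $W\ge-2\varphi$, the first inequality gives $3\Theta\ge\frac12-\eta'$. Choose $\delta$, $\beta$ and $R_0$ such that $\eta'\le\eta/8$. Then $\Theta\ge1/8$, and \eqref{c1} holds.
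\end{proof}

\subsection{Correcting the Marangoni term}

By Lemma~\ref{L1} and \eqref{b3},
\begin{equation}\label{d3}
\Big|\int\alpha\sigma_x\Big|\le C(GN)^{1/2}(K\cD/S)^{1/2}.
\end{equation}
This suffices when $S\ge1$. For smaller slopes we use a primitive of $\sigma$, localized at the intermediate scale $r:=R^{2/3}$. Set
\[
k_r(x):=\Big(1-\frac xr\Big)\mathbf 1_{(0,r)}(x),\qquad\Sigma:=k_r*\sigma,\qquad\cC(z,t):=\frac1D\int\alpha\Sigma .
\]

\begin{lemma}\label{L3}
Let $S\le2$. Then $|\cC|\le CK^{1/6}\log K$ and, for each $\varepsilon>0$,
\[
\Big|\partial_t\cC-\int\alpha\sigma_x\Big|\le\varepsilon GN+C_\varepsilon(1+\cD)K\log K .
\]
\end{lemma}

\begin{proof}
We have $(k_r*w)_x=w-P_rw$, where $P_rw(x)$ is the mean of $w$ over $(x-r,x)$. So \eqref{b3} gives
\begin{equation}\label{d4}
\begin{gathered}
\|\Sigma\|_\infty\le r^{3/4}\|\sigma\|_4\le CR^{1/2},\qquad\|\Sigma_x\|_2\le C,\\
\|\Sigma_x\|_\infty\le C(1+\cD)^{1/4},\qquad\|\Sigma_{xx}\|_2\le C\cD^{1/2}.
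\end{gathered}
\end{equation}
By \eqref{d1}, $\|\log h\|_\infty\le C\log K$. An integration by parts thus shows that
\begin{equation}\label{d5}
\Big|\int\alpha w\Big|\le C\log K\int\big(|\psi_xw|+\psi|w_x|\big)\qquad\text{for } w\in W^1_1(\T).
\end{equation}
Furthermore, $R^{-\beta}\le2K$ and $\beta\le3/5$, whence
\[
\|\psi\|_\infty+\|\psi_x\|_1\le CR^{-\beta}\le CK,\qquad\|\psi\|_2\le CR^{1/2-\beta}\le CK^{1/6}.
\]
Taking $w=\Sigma$ in \eqref{d5} proves the bound on $\cC$.

By \eqref{b2}, $\Sigma_t=(1-P_r)(D\sigma_x+Eu)+k_r*f$. Therefore
\[
D\Big(\partial_t\cC-\int\alpha\sigma_x\Big)=-\int\alpha P_r(D\sigma_x+Eu)+\int\alpha\,(k_r*f)+\int\alpha Eu+\int\alpha_t\Sigma .
\]
Call the four terms $I_1,\dots,I_4$. Since $\|P_rw\|_\infty\le r^{-1/2}\|w\|_2$ and $N\ge c$, Lemma~\ref{L1} gives
\[
|I_1|\le CKSR^{-1/3}N^{1/3}\cD^{1/2}=C(GN)^{1/3}K^{2/3}\cD^{1/2}.
\]
From \eqref{d5} and $\|k_r*f\|_\infty+\|(k_r*f)_x\|_1\le3\|f\|_1$ we get $|I_2|\le C\cD K\log K$. Next, $\alpha_t=-\psi(v_x+vh_x/h)_x$, so
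\[
I_4=\int v\Big[(\psi\Sigma)_x\frac{h_x}h-(\psi\Sigma)_{xx}\Big].
\]
Using $\int(u^2+v^2)/h\le\cD$, \eqref{d4} and Lemma~\ref{L1}, we find
\begin{align*}
|I_3|+|I_4|&\le CX\cD^{1/2}\big(1+R^{-1}\|\Sigma\|_\infty+\|\Sigma_x\|_\infty\big)+\|\psi\|_\infty\|v\|_2\|\Sigma_{xx}\|_2\\
&\le C(GN)^{1/2}(K\cD)^{1/2}+C(GN)^{1/4}\big(K(1+\cD)\big)^{3/4}+CK\cD .
\end{align*}
Young's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

Let $K$ be large. Let $[t_1,t_2]\subset(0,T)$ be an interval on which $K\le M\le2K$, with $M(t_1)=K$ and $M(t_2)=2K$. Fix a continuous $\zeta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define the corrected entropy and its supremum by
\[
\Psi(z,t):=\Phi(z,t)-\zeta(S)\,\cC(z,t),\qquad\tilde M(t):=\sup_z\Psi(z,t).
\]
Note that $S$ does not depend on $t$. By Lemma~\ref{L3}, $|\Psi-\Phi|\le\delta K/2$ if $K$ is large enough.

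As $R\to0$, $\Psi$ tends to zero uniformly on $[t_1,t_2]$. So the supremum is attained in a fixed compact set, and $\tilde M$ is Lipschitz continuous. For almost every $t$ we then have $\tilde M'(t)=\partial_t\Psi(z,t)$, where $z$ is a maximizer. Such a $z$ satisfies $\Phi(z,t)\ge M(t)-\delta K$, so Lemma~\ref{L2} applies. By \eqref{b4},
\[
\partial_t\Psi=-\frac13Q_\psi(h)+(1-\zeta(S))\int\alpha\sigma_x-\zeta(S)\Big(\partial_t\cC-\int\alpha\sigma_x\Big).
\]
We estimate the three terms by Lemma~\ref{L2}, \eqref{d3} and Lemma~\ref{L3}. For small $\varepsilon$ the terms containing $GN$ are absorbed, and we obtain $\tilde M'\le C(1+\cD)K\log K$. Since $\tilde M(t_2)-\tilde M(t_1)\ge K/2$,
\[
\int_{t_1}^{t_2}(1+\cD)\,dt\ge\frac c{\log K}.
\]
If $M$ were unbounded on $[0,T)$, there would be non-overlapping intervals of this kind for $K=2^k$ and all large $k$. As $\sum1/k$ diverges, this contradicts \eqref{b1}. Hence $M$ is bounded, and \eqref{d1} proves the theorem. \qed

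\section{Global existence and convergence}\label{sec:ge}

\subsection{Local solutions}

For local well-posedness see also \cite{Br20}. We include a short argument in the spaces that we need.

\begin{proposition}\label{P2}
Assume \emph{(H1)}. Admissible data give rise to a unique maximal strong solution, defined on $[0,T_*)$ and smooth for $t>0$. If $T_*<\infty$, then, as $t\to T_*$, $(h,\Gamma)(t)$ does not converge in $H^2\times H^1$ to a pair with positive height.
\end{proposition}

\begin{proof}
We use the following result \cite[Section~5.1]{PS16}, in which maximal $L_2$-regularity is supplied by \cite{dS64}. Let $X_1\subset X_0$ be densely embedded Hilbert spaces and let $V$ be open in $(X_0,X_1)_{1/2,2}$. Let $\mathcal A:V\to\mathcal L(X_1,X_0)$ be locally Lipschitz continuous, and suppose that each $-\mathcal A(U)$ generates an analytic semigroup. Then $U_t+\mathcal A(U)U=0$, $U(0)\in V$, has a unique maximal solution in $L_{2,loc}(X_1)\cap H^1_{loc}(X_0)$. If its lifetime is finite, the solution has no limit in $V$ at that time.

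Extend $\sigma$ smoothly to $\mathbb R$. On $\T$, take $X_0=L_2\times L_2$, $X_1=H^4\times H^2$, and
\[
V=\{(h,\Gamma)\in H^2\times H^1:\ h>0,\ d>0\},\qquad d:=D+hE/4,
\]
\[
\mathcal A(h,\Gamma)\binom k\gamma=\partial_x\binom{\frac13h^3k_{xxx}+\frac12h^2\sigma'(\Gamma)\gamma_x}{\frac12h^2\Gamma k_{xxx}-(D+hE)\gamma_x}.
\]
The map $\mathcal A$ is smooth. Conjugate $\mathcal A(h,\Gamma)$ by $(k,\gamma)\mapsto(k,\gamma-\lambda k)$, where $\lambda$ is smooth and uniformly close to $3\Gamma/(2h)$. The result is
\[
\begin{pmatrix}\frac13h^3\partial_x^4&\frac12h^2\sigma'(\Gamma)\partial_x^2\\0&-d\,\partial_x^2\end{pmatrix}
\]
plus an arbitrarily small element and a compact element of $\mathcal L(X_1,X_0)$. The negative of this triangular operator generates an analytic semigroup, and both perturbations preserve that property. So the abstract result applies.

Smoothness for $t>0$ follows from Angenent's parameter trick \cite{An90,PS16}, applied to $U(at,x+bt)$ for $(a,b)$ near $(1,0)$. Evenness is preserved by uniqueness. Finally, $u\in L_{2,loc}([0,T_*);L_\infty)$, so testing \eqref{a2} with the negative part of $\Gamma$ shows that $\Gamma\ge0$.
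\end{proof}

\subsection{Continuation}

\begin{lemma}\label{L4}
Assume \emph{(H1)--(H2)}. If $\inf_{[0,T_*)\times\T}h>0$, then $T_*=\infty$.
\end{lemma}

\begin{proof}
Constants now also depend on $\inf h$. With $j:=hv$ and $q:=d\,\Gamma_x$, the system becomes
\[
h_t=-j_x,\qquad\Gamma_t+\tfrac32(\Gamma v)_x=q_x,\qquad D\le d\le C.
\]
The weight $h^{-3/2}$ cancels the terms containing $v_x$ in the $L_2$-estimate for $\Gamma$:
\[
\frac d{dt}\int\frac{\Gamma^2}{h^{3/2}}=-2\int\frac{d\,\Gamma_x^2}{h^{3/2}}+\int\frac{h_x}{h^{5/2}}\Big(3d\,\Gamma\Gamma_x-\frac34\Gamma^2v\Big).
\]
Since $\|h_x\|_2\le C$ and $\|\Gamma\|_\infty^2\le C\|\Gamma\|_2\|\Gamma\|_{H^1}$, we obtain
\begin{equation}\label{e1}
\frac d{dt}\int\frac{\Gamma^2}{h^{3/2}}+c\|\Gamma_x\|_2^2\le C(1+\cD)\|\Gamma\|_2^2 .
\end{equation}
Suppose that $T_*<\infty$. Then $\|\Gamma\|_2$ is bounded, and $Y:=1+\int(3j^2/h^3+q^2)$ belongs to $L_1(0,T_*)$.

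Differentiate $3j/h^3=h_{xxx}+3\sigma_x/(2h)$ in time and test with $j$. Likewise, test $q_t=(d\,\Gamma_t)_x+\frac E4(h_t\Gamma_x-h_x\Gamma_t)$ with $q$. The sum is
\begin{align*}
\frac{Y'}2+\|j_{xx}\|_2^2+\int d\,q_x^2={}&\int j_x\Big(\frac{3j\sigma_x}{2h^2}-\frac{9j^2}{2h^4}-\frac E4q\Gamma_x\Big)-\frac14\int Eqh_x\Gamma_t\\
&+\int v_x\Big(\frac32d\,\Gamma q_x-\frac34q^2-\frac32\sigma_t\Big).
\end{align*}
Let $Z:=\|j\|_{H^2}$. As $\|h_{xxx}\|_2^2\le CY$, interpolation gives $\|h_x\|_\infty\le CY^{1/8}$ and
\[
P:=\|j_x\|_\infty+\|v_x\|_\infty+\|v\|_\infty\|h_x\|_\infty\le C\big(Y^{1/8}Z^{3/4}+Y^{1/2}Z^{1/4}\big).
\]
After inserting the equation for $\Gamma_t$, the right-hand side of the identity is at most $C(P+Y^{5/8})\|q_x\|_2+CP^2+CPY$. By Young's inequality,
\begin{equation}\label{e2}
Y'+c\big(Z^2+\|q_x\|_2^2\big)\le CY^2 .
\end{equation}
Since $Y$ is integrable, Gronwall's lemma bounds $Y$ on $(T_*/2,T_*)$, and $Z$ and $\|q_x\|_2$ are square integrable there. The equations and the definitions of $j$ and $q$ now show that $(h,\Gamma)\in L_2(H^4\times H^2)\cap H^1(L_2\times L_2)$ on this interval. Hence $(h,\Gamma)(t)$ converges in $H^2\times H^1$ as $t\to T_*$, which contradicts Proposition~\ref{P2}.
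\end{proof}

\subsection{Proof of Theorem~\ref{T1} and Corollary~\ref{C1}}

Proposition~\ref{P2}, Theorem~\ref{T2} and Lemma~\ref{L4} yield a unique global solution, smooth for $t>0$. To study large times, we compute
\[
\frac d{dt}\int\log h=\frac13\int hh_{xx}^2-\frac12\int h_x\sigma_x .
\]
We have $\|h_x\|_2^4\le\|h\|_1\int hh_{xx}^2$, and $\int\log h$ is bounded above. So \eqref{b1} and \eqref{b3} give
\[
\int_0^t\big(\|h_x\|_2^4+\cD\big)\le C(1+\sqrt t).
\]
Thus $\|h_x\|_2+\cD\to0$ along a sequence of times tending to infinity. Whenever $\cD\le1$, we have $\|\Gamma-\bar\Gamma\|_\infty\le C\cD^{1/2}$. Therefore $\cE\to0$ along this sequence, and by monotonicity $\cE(t)\to0$ as $t\to\infty$. In particular $h\to\bar h$ uniformly, so $h\ge c$ for all times.

It follows that $\cE\le C\cD$. Indeed, if $\cD\le1$ we use Poincar\'e's inequality and the bound on $\Gamma-\bar\Gamma$; otherwise $\cE\le\cE(0)\cD$. By \eqref{b1}, $\cE$ decays exponentially, and so do $\|h-\bar h\|_{H^1}$ and $\|\Gamma-\bar\Gamma\|_1$.

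For large $t$, the interval $(t-1,t)$ contains a time at which $\cD\le1$, and at that time $\|\Gamma\|_\infty+Y\le C$. Integrating \eqref{e1} and \eqref{e2} from there gives $Y(t)\le C$. Hence $\Gamma$ is bounded in $H^1$, and interpolation gives exponential convergence in $L_\infty$. This proves Theorem~\ref{T1}.

For Corollary~\ref{C1}, multiply $\sigma'$ by a smooth, nonnegative, compactly supported cutoff which equals $1$ on the range of $\Gamma$. The new law satisfies (H1)--(H2). By uniqueness, the given solution coincides on $[0,T_*)$ with the global solution for the new law. Proposition~\ref{P2} then forces $T_*=\infty$, and the remaining properties follow from Theorem~\ref{T1}. \qed

\begin{remark}
Two cases are not settled here. For the linear law, Corollary~\ref{C1} leaves open the possibility that $\Gamma$ becomes unbounded. The system is then invariant under $(x,t,h,\Gamma)\mapsto(\lambda x,\lambda^2t,\lambda^{2/3}h,\lambda^{-2/3}\Gamma)$, and both $\int h_x^2$ and $\int\Gamma$ are supercritical for this scaling. For $D=0$, the corrector $\cC$ is not available, and we do not know whether Marangoni stresses can rupture the film.
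\end{remark}

\end{document}
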